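\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\cn}{\mathrm{cn}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\iHom}{\underline{\operatorname{Hom}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\APerf}{APerf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
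\DeclareMathOperator{\colim}{colim}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{notation}[subsubsection]{Notation}

\title{Tannaka duality without rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Deligne's intrinsic characterization of Tannakian categories from gerbes to stacks. In characteristic zero, a Noetherian tensor $\infty$-category is the category of quasicoherent sheaves on a derived higher stack with a flat atlas if and only if its residue categories are rigid and satisfy Deligne's condition on exterior powers. We assume no fiber functor, no resolution property and no finite type hypothesis. We also show that every fiber functor on a Noetherian stack of characteristic zero comes locally from a point, whatever the diagonal may be. As an application, every compact complex space has the same coherent derived category as an fpqc stack.
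\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Tannakian formalism answers two questions. The \emph{reconstruction} problem asks whether a geometric object is determined by its symmetric monoidal category of sheaves. The \emph{recognition} problem asks which symmetric monoidal categories arise in this way. For gerbes in characteristic zero, both were settled by Deligne:

\begin{theorem}[\cite{Deligne} theorems 1.12 and 7.1]\label{deligne}
Let $\mathcal T$ be an essentially small rigid abelian symmetric monoidal category in which the endomorphisms of the unit form a field $k$ of characteristic zero. Assume that every object has a vanishing exterior power. Then $\mathcal T$ admits an exact faithful symmetric monoidal functor to finite dimensional vector spaces over an extension of $k$. The fiber functors on $\mathcal T$ form an affine gerbe, whose category of representations is $\mathcal T$.
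\end{theorem}

Reconstruction has since been extended far beyond gerbes. After work of Lurie \cite{LurieTannaka, DAGVIII, SAG}, Hall and Rydh \cite{HR}, and Bhatt and Halpern-Leistner \cite{BHL}, Stefanich proved the following:

\begin{theorem}[\cite{Stefanich}]\label{stefanich}
Let $X$ be a quasi-compact spectral geometric stack with quasi-affine diagonal. For every connective $E_\infty$-ring $R$, the space $X(R)$ is equivalent to the space of colimit preserving symmetric monoidal functors $\QCoh(X)^\cn \to \Mod_R^\cn$.
\end{theorem}

Reconstruction in derived algebraic geometry is studied by Mundinger and Sahai \cite{MS}. Less is known about recognition. Sch\"appi \cite{Schappi1, Schappi2} treats stacks with the resolution property. Derived versions are due to Lurie \cite{DAGVIII}, Wallbridge \cite{Wallbridge}, Iwanari \cite{Iwanari}, and Nuiten, To\"en and Vezzosi \cite{NTV}. These results assume either that a fiber functor is given or that there are enough dualizable objects. The reason is that Deligne builds his fiber functor out of frames of dualizable objects, and a coherent sheaf whose rank jumps has no frames.

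In this paper we solve the recognition problem for Noetherian categories in characteristic zero. By a \emph{tensor category} we mean a $\QQ$-linear presentably symmetric monoidal $\infty$-category $\A$ which is complete Grothendieck prestable, as in \cite{Stefanich}. We call $\A$ \emph{Noetherian} if it satisfies the standard finiteness theorems for coherent sheaves, including the Artin--Rees lemma for Tor and Ext (definition \ref{def noetherian}). Attached to $\A$ is its stack of fiber functors
\[
\Spec(\A) : R \mapsto \Map_{\CAlg(\Pr^L)}(\A, \Mod_R^\cn).
\]
One may speak of prime ideals $P$ of $\pi_0(\one)$. Each has a \emph{residue category} $\kappa(P)$, an ordinary abelian symmetric monoidal category formed in the same way as the residue field of a prime ideal of a ring. Our main result says that the residue categories carry the only obstruction to geometricity.

\begin{theorem}\label{main recognition}
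Let $\A$ be a Noetherian tensor category. The following are equivalent:
\begin{enumerate}[\normalfont (1)]
\item For every prime $P$, each object of $\kappa(P)$ is dualizable and has a vanishing exterior power.
\item $\A$ is equivalent to $\QCoh(X)^\cn$ for some $\infty$-geometric stack $X$.
\item $\Spec(\A)$ is $\infty$-geometric, and $\A \to \QCoh(\Spec(\A))^\cn$ is an equivalence.
\end{enumerate}
\end{theorem}

An $\infty$-geometric stack is, roughly, an fpqc stack with a flat hypercover by affine schemes (definition \ref{def atlas}). We do not claim that $\Spec(\A)$ is truncated, or that its atlas is Noetherian.

The second half of theorem \ref{deligne} also extends. Theorem \ref{stefanich} fails without some condition on the diagonal, already for the classifying stack of an elliptic curve. We show that the failure only concerns isomorphisms between fiber functors: locally, there are no unexpected fiber functors.

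\begin{theorem}\label{main duality}
Let $X$ be an $\infty$-geometric stack over $\QQ$ with an atlas $U \to X$, where $U$ is affine and Noetherian. Let $\widetilde X = \Spec(\QCoh(X)^\cn)$.
\begin{enumerate}[\normalfont (1)]
\item For every colimit preserving symmetric monoidal functor $F: \QCoh(X)^\cn \to \Mod_R^\cn$ there are a faithfully flat map $R \to R'$ and a point $x \in X(R')$ with $R' \otimes_R F \simeq x^*$.
\item The map $U \to \widetilde X$ is an atlas, and $\QCoh(\widetilde X)^\cn \simeq \QCoh(X)^\cn$.
\item The stack $U \times_{\widetilde X} U$ is the affinization of $U \times_X U$ over $U$, in the sense of notation \ref{affinization}. The conclusion of theorem \ref{stefanich} holds for $X$ if and only if $U \times_X U$ maps isomorphically to its affinization.
\end{enumerate}
\end{theorem}

This applies to all derived Artin $n$-stacks of finite presentation over a field of characteristic zero, with arbitrary stabilizers, and to classifying stacks of affine group schemes of infinite type over such a field. Part (1) also holds for all quasi-compact quasi-separated algebraic stacks over $\QQ$ (corollary \ref{qcqs}).

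The hypotheses of theorem \ref{main recognition} can be checked for categories which do not come from algebraic geometry:

\begin{corollary}\label{main gaga}
Let $Z$ be a compact complex analytic space, or a Noetherian formal scheme over $\QQ$. There is a canonical $\infty$-geometric stack $Z^{\mathrm{alg}}$ and a t-exact equivalence between $\mathrm D^b_{\mathrm{coh}}(Z)$ and the category of bounded complexes on $Z^{\mathrm{alg}}$ with Noetherian homotopy sheaves. This equivalence is symmetric monoidal on hearts.
\end{corollary}

Here is an outline of the proof. We first construct a t-exact functor out of $\A$ which is only \emph{lax} symmetric monoidal, by adjoining generic sections of all coherent objects and then killing cohomology. This uses no duals. Cramer's rule shows that the functor is strictly monoidal generically on each prime, and the Artin--Rees lemma lets us complete it there. The product of these completions over all primes is a faithfully flat fiber functor. A second use of the killing procedure compares it with an arbitrary fiber functor.

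Several ingredients have precedents. Adjoining sections is Deligne's method. Killing cohomology by attaching cells comes from the theory of affine stacks \cite{Toen, DAGVIII}. The category in which we do this is a variant of the pro-coherent modules of \cite{BCN}. Automatic coherence of tensor functors (proposition \ref{coherence}) is due to Lurie for Noetherian stacks with affine diagonal \cite{SAG}. Characteristic zero is used essentially in theorem \ref{deligne} and lemma \ref{killing}, and we make no claims in other characteristics.

\subsection{Conventions and notation}

Categories are $\infty$-categories, and rings are connective $E_\infty$-algebras over $\QQ$ unless stated otherwise. Stacks are fpqc sheaves on rings, with values in a sufficiently large universe. Grading is homological, so an object is \emph{bounded above} if $\pi_i$ vanishes for $i \gg 0$. A \emph{bounded filtered colimit} is a filtered colimit of uniformly bounded above objects. We write $\Map$, $\Hom$ and $\iHom$ for mapping spaces, mapping spectra and internal Homs. We write $\APerf(R)$ for the category of almost perfect $R$-modules. These are the bounded below $K$ such that $\Hom_R(K,-)$ preserves bounded filtered colimits. For Grothendieck prestable categories we refer to \cite{SAG} appendix C.

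\section{Noetherian tensor categories}

This section sets up the objects of the paper. In \ref{ss residue} we define Noetherian tensor categories and their residue categories. In \ref{ss stacks} we define $\infty$-geometric stacks and prove the implication $(2) \Rightarrow (1)$ of theorem \ref{main recognition}. In \ref{ss coflat} we introduce our main tool, coflat algebras.

\subsection{Residue categories}\label{ss residue}

Let $\A$ be a tensor category, regarded as the connective half of $\Sp(\A)$. Its heart is symmetric monoidal, with unit $\Ocal = \pi_0(\one)$. An \emph{ideal} is a subobject $I$ of $\Ocal$, and $IM$ denotes the image of $\pi_0(I \otimes M) \to M$. We call the Noetherian objects of the heart \emph{coherent}.

\begin{definition}\label{def noetherian}
We say that $\A$ is \emph{Noetherian} if the following conditions hold:
\begin{enumerate}[\normalfont (N1)]
\item Every object of the heart is the union of its coherent subobjects, and coherent objects are compact in $\A_{\leq n}$ for all $n \geq 0$.
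\item Each $\pi_i(\one)$ is coherent.
\item Let $N$ be coherent, and let $E$ be one of the functors $\pi_i(N \otimes -)$ or $\pi_i \iHom(N,-)$. Then $E$ preserves coherent objects. For every coherent $M$ and ideal $I$, the image of $E(I^nM) \to E(M)$ lies in $I\,E(M)$ for $n \gg 0$.
\end{enumerate}
We denote by $\C \subseteq \Sp(\A)$ the category of bounded below objects with coherent homotopy objects, and call them \emph{almost perfect}.
\end{definition}

\begin{remark}\label{basic}
The category $\C$ is essentially small, contains $\one$, and is closed under tensor products and truncations. For $K \in \C$ the functors $\Hom(K,-)$ and $\iHom(K,-)$ preserve bounded filtered colimits. The functor $\Ind(\C^\cn) \to \A$ is therefore fully faithful on truncated objects. It is left exact and its image contains the heart, so induction on Postnikov towers shows that it is an equivalence on truncated objects. Thus $\A$ is the completion of $\Ind(\C^\cn)$. By \cite{SAG} propositions C.3.6.3 and C.4.6.1, a point of $\Spec(\A)(R)$ is the same as an exact, right t-exact, symmetric monoidal functor $\C \to \Mod_R$.
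\end{remark}

An ideal $P \neq \Ocal$ is \emph{prime} if $IJ \subseteq P$ implies $I \subseteq P$ or $J \subseteq P$. The usual maximality arguments give two facts. Every ideal $I$ contains a finite product of primes containing $I$. Every nonzero coherent object has a subobject with prime annihilator.

\begin{definition}
Let $P$ be a prime and $S = \Ocal/P$. A coherent object is \emph{negligible} (at $P$) if it is killed by an ideal $I \not\subseteq P$. An object of $\C$ is negligible if its homotopy objects are. Let $\Coh(S)$ be the category of coherent objects killed by $P$. The \emph{residue category} $\kappa(P)$ is the Serre quotient of $\Coh(S)$ by the negligible objects. We call $\A$ \emph{residually Tannakian} if it is Noetherian and satisfies condition (1) of theorem \ref{main recognition}.
\end{definition}

Negligible objects form a tensor ideal, so $\kappa(P)$ is symmetric monoidal. Its unit is simple. In the residually Tannakian case theorem \ref{deligne} applies to $\kappa(P)$, and each $V \in \Coh(S)$ has a rank $\rk V$.

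An $S$-module in $\Sp(\A)$ is almost perfect if its underlying object is. By the Bar resolution, such modules are closed under $\otimes_S$, and $\Hom_S(K,-)$ preserves bounded filtered colimits when $K$ is almost perfect.

\begin{remark}\label{duality data}
Let $V \in \Coh(S)$ be dualizable in $\kappa(P)$. The duality may be represented by maps in $\Coh(S)$
\[
e : \pi_0(V' \otimes V) \to S, \qquad S \leftarrow W \xrightarrow{c} \pi_0(V \otimes V'),
\]
where $W \to S$ has negligible kernel and cokernel. For $c$ this is the calculus of fractions. The evaluation is defined on a subobject with negligible quotient, because $S$ has no nonzero negligible subobjects. It becomes everywhere defined after we replace $V'$ by $\pi_0(I \otimes V')$ for a suitable $I \not\subseteq P$.
\end{remark}

\begin{definition}
A \emph{flat fiber functor} on a Noetherian tensor category $\A$ is a point $\omega \in \Spec(\A)(A)$ which is left exact and conservative, sends $\C$ to $\APerf(A)$, and is \emph{closed}. The last condition means that
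\[
\omega(\iHom(K,M)) \to \Hom_A(\omega K, \omega M)
\]
is an isomorphism for $K \in \C$ and $M$ bounded above. By d\'evissage and bounded filtered colimits, it is enough to check this for $K$ and $M$ coherent.
\end{definition}

\begin{example}
The Artin--Rees condition for Ext cannot be dropped from theorem \ref{main recognition}. Let $\A$ be the category of arrows in $\Mod_\QQ^\cn$, with the pointwise tensor product. All other hypotheses hold, and both residue categories are finite dimensional vector spaces. The ideal $I = (0 \to \QQ)$ satisfies $I^2 = I$ but is not a summand of $\Ocal$. This cannot happen for a finitely generated ideal on a stack.
\end{example}

\subsection{$\infty$-geometric stacks}\label{ss stacks}

\begin{definition}\label{def atlas}
A \emph{covering class} is a class $\Fcal$ of surjective maps of stacks, closed under composition and base change, with the following property. For every $Z \to Y$ in $\Fcal$ with $Y$ affine, there is $V \to Z$ in $\Fcal$ with $V$ affine and faithfully flat over $Y$. An \emph{atlas} of $X$ is a map from an affine scheme to $X$ which belongs to some covering class. We say that $X$ is \emph{$\infty$-geometric} if it has an atlas.
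\end{definition}

A geometric stack in the sense of \cite{Stefanich} is $\infty$-geometric if it and all its iterated diagonals are quasi-compact. One takes for $\Fcal$ the faithfully flat geometric morphisms with the same property.

\begin{lemma}\label{stacks}
Let $p: U = \Spec(A) \to X$ be an atlas in a covering class $\Fcal$.
\begin{enumerate}[\normalfont (1)]
\item $X$ has a semisimplicial hypercover by affine schemes $U_\bullet$, with $U_0 = U$, whose face maps are faithfully flat and belong to $\Fcal$.
\item $\QCoh(X)^\cn$ is a tensor category, and $p^*$ is left exact and conservative.
\item If $p^*K$ is almost perfect and $M$ is bounded above, then $p^*\iHom(K,M) = \Hom_A(p^*K,p^*M)$.
\item If $M \in \Mod_A$ is bounded above, then $p^*p_*M = \Gamma(U \times_X U, \mathrm{pr}_2^*M)$. The functor $p_*$ preserves bounded filtered colimits.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $Z \to Y$ be a map of affines in $\Fcal$. Choose $V \to Z$ in $\Fcal$ with $V$ affine and faithfully flat over $Y$, and then $V' \to V$ with $V'$ affine and faithfully flat over $Z$. If $M$ is a discrete module on $Y$, then $M_Z \to M_{V'}$ is injective on homotopy groups and factors through the discrete module $M_V$. So $M_Z$ is discrete, and it is nonzero if $M$ is. Hence $Z \to Y$ is faithfully flat.

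Now construct $U_n$ inductively, with a map in $\Fcal$ to the matching object $Z_n$. Each face map $Z_n \to U_{n-1}$ is a composite of base changes of the maps $U_j \to Z_j$ for $j < n$. It therefore lies in $\Fcal$, and $U_n$ exists. This proves (1).

By flat hyperdescent (\cite{SAG} sections A.5 and D.6.3) we have $\QCoh(X) = \lim \QCoh(U_n)$, which gives (2). In (3), the internal Homs on the $U_n$ are compatible with flat base change, so they assemble to the internal Hom on $X$.

For (4), the projection $U_n \times_X U \to U$ lies in $\Fcal$. By (1) its source has a hypercover by affines flat over $U$. Thus $\Gamma(U_n \times_X U, \mathrm{pr}_2^*M)$ is a totalization of uniformly bounded above modules. Such totalizations commute with filtered colimits, and with flat base change along $U_m \to U_n$. These modules therefore assemble to $p_*M$.
\end{proof}

\begin{proposition}\label{necessity}
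Let $p: \Spec(A) \to X$ be an atlas, and let $\A = \QCoh(X)^\cn$.
\begin{enumerate}[\normalfont (1)]
\item If $A$ is Noetherian then $\A$ is Noetherian.
\item If $\A$ is Noetherian then it is residually Tannakian, and $p^*$ is a flat fiber functor.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $M$ be in the heart, and write $p^*M$ as the union of its finitely generated submodules $M_\alpha$. By lemma \ref{stacks}(4), $M$ is the union of the preimages of the subobjects $\pi_0 p_*M_\alpha \subseteq \pi_0 p_*p^*M$. The pullback of such a preimage is contained in $M_\alpha$. It follows that the coherent objects are those with finitely generated pullback, and that they exhaust $M$. For coherent $N$ the functor $\Hom(N,-)$ preserves bounded filtered colimits, being a totalization over $U_\bullet$ of functors which do. This proves (N1) and (N2).

By lemma \ref{stacks}(3) we may check (N3) over $A$. There $\bigoplus_n E(I^nM)$ is a homology module of a complex of finitely generated graded modules over the Rees algebra of $I$. It is thus finitely generated, which implies (N3).

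(2) By lemma \ref{stacks}(4) and adjunction, $p^*$ sends $\C$ to $\APerf(A)$. So $p^*$ is a flat fiber functor. Let $V \in \Coh(S)$, where $S = \Ocal/P$. The Fitting ideals of $p^*V$ over $p^*S$ descend to subobjects of $S$. Let the $r$-th one be the first which is nonzero. Away from its zero locus, $p^*V$ is locally free of rank $r$.

Set $V' = \pi_0\iHom(V,S)$. Then $\wedge^{r+1}V$ is negligible, and so are the kernel and cokernel of $\pi_0(V \otimes V') \to \pi_0\iHom(V,V)$. Indeed, their pullbacks are finitely generated and supported on the zero locus of the Fitting ideal. The identity of $V$ thus defines a coevaluation in $\kappa(P)$. The triangle identities hold away from the same locus, hence in $\kappa(P)$.
\end{proof}

\subsection{Coflat algebras}\label{ss coflat}

Let $\D \subseteq \widehat\D$ be either $\C \subseteq \Sp(\A)$ for a Noetherian tensor category $\A$, or $\APerf(R) \subseteq \Mod_R$ for an arbitrary ring $R$.

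\begin{notation}
Let $\Pcal(\D) = \Ind(\D^\op)$ be the category of exact functors $\D \to \Sp$, and write $h^K = \Hom(K,-)$. We abbreviate $\Pcal(\APerf(R))$ to $\Pcal(R)$. We use the Day convolution, for which $h^K \otimes h^L = h^{K \otimes L}$. Its commutative algebras, which we just call algebras, are the exact lax symmetric monoidal functors.

We extend $\Phi = \colim h^{K_\alpha}$ to $\widehat\D$ by setting $\Phi(M) = \colim \Hom(K_\alpha, M)$. The pairing $(\Phi,M) \mapsto \Phi(M)$ is lax symmetric monoidal. It preserves colimits in $\Phi$ and bounded filtered colimits in $M$, and
\begin{equation}\label{day}
(\Phi \otimes h^K)(M) = \Phi(\iHom(K,M)).
\end{equation}
If $\Phi \in \Pcal(\C)$ is t-exact on $\C$, then $\pi_i\Phi(M) = \Phi(\pi_iM)$ for all bounded above $M$, by remark \ref{basic}.
\end{notation}

\begin{definition}
Let $T$ be an algebra in $\Pcal(\D)$. The \emph{coflat} $T$-modules form the smallest class which contains $T \otimes h^K$ for all connective $K \in \D$ and is closed under extensions, retracts and filtered colimits. A map of algebras $T \to T'$ is \emph{faithfully coflat} if its cofiber is a coflat $T$-module. When $T$ is not mentioned, it is the unit.
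\end{definition}

Coflat modules are closed under tensor products and base change. Faithfully coflat maps are closed under base change and sequential composition. A coflat object is left t-exact on $\widehat\D$. Consequently, if $T$ is coflat and $T \to T'$ is faithfully coflat, then $\pi_0T(M) \to \pi_0T'(M)$ is injective for $M \in \widehat\D_{\leq 0}$.

\begin{lemma}\label{killing}
Every algebra $T$ admits a faithfully coflat map $T \to T'$ with $T'$ right t-exact on $\D$.
\end{lemma}

\begin{proof}
Let $E = \bigoplus h^K$, with one summand for each connective $K$ and each element of $\pi_{-1}T(K)$. There is a tautological map $\Sigma^{-1}E \to T$. Put
\[
T_1 = T \otimes_{\Sym(\Sigma^{-1}E)} \one.
\]
Apply $\Sym$ to the two step filtration $\Sigma^{-1}E \to 0$ and base change to $T$. This gives an exhaustive increasing filtration of $T_1$ with graded pieces $T \otimes \Sym^j(E)$, $j \geq 0$. In characteristic zero $\Sym^j(E)$ is a retract of $E^{\otimes j}$, so $T \to T_1$ is faithfully coflat. This map is zero on $\pi_{-1}T(K)$ for every connective $K$.

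Iterate, and let $T'$ be the colimit. Then $\pi_{-1}T'(\Sigma^iK) = 0$ for all connective $K$ and all $i \geq 0$, so $T'(K)$ is connective.
\end{proof}

Let $\iota: \Mod_R \to \Pcal(R)$ be the fully faithful symmetric monoidal left adjoint to evaluation at $R$. It satisfies $\iota(L)(M) = L \otimes_R M$ for all $M \in \Mod_R$.

\begin{lemma}\label{flat}
Let $T \in \Pcal(R)$ be a faithfully coflat algebra which is right t-exact on $\APerf(R)$. Then $T = \iota(R')$ for a faithfully flat $R$-algebra $R'$.
\end{lemma}

\begin{proof}
The algebra $R' = T(R)$ is connective. The counit $\iota(R') \to T$ is an isomorphism on perfect modules. An almost perfect module receives maps from perfect modules with arbitrarily connective cofiber, and both functors are right t-exact. So the counit is an isomorphism. Now $\iota(R')$ and $\iota(R'/R)$ are coflat, so tensoring with $R'$ and with $R'/R$ is left t-exact. Both modules are thus flat.
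\end{proof}

\begin{lemma}\label{omega coflat}
The restriction to $\C$ of a flat fiber functor $\omega$ is a faithfully coflat algebra in $\Pcal(\C)$. Its extension agrees with $\omega$ on bounded above objects.
\end{lemma}

\begin{proof}
Any $\Phi \in \Pcal(\C)$ is the filtered colimit of the $h^K$, indexed by pairs $(K, \xi \in \Omega^\infty\Phi(K))$. If $\Phi$ is left t-exact then $\Omega^\infty\Phi(\tau_{\geq 0}K) = \Omega^\infty\Phi(K)$. The pairs with $K$ connective are then cofinal, so $\Phi$ is coflat. This applies to the cofiber of $h^{\one} \to \omega$, since $\pi_0\Hom(\one,N) \to \omega(N)$ is injective for coherent $N$ by faithfulness. The last claim follows from remark \ref{basic}.
\end{proof}

\section{Existence of fiber functors}

Throughout this section $\A$ is residually Tannakian. Our aim is the following:

\begin{theorem}\label{existence}
$\A$ admits a flat fiber functor.
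\end{theorem}

We construct it at the generic point of a prime in \ref{ss generic}, on the formal neighborhood of that point in \ref{ss completion}, and globally in \ref{ss product}. In the first two steps we fix a prime $P$ and write $S = \Ocal/P$.

\subsection{Generic sections}\label{ss generic}

\begin{proposition}\label{generic}
There is a t-exact algebra $B_P \in \Pcal(\C)$, with $\Lambda = B_P(S) \neq 0$, such that:
\begin{enumerate}[\normalfont (1)]
\item $B_P$ vanishes on negligible objects.
\item For $V \in \Coh(S)$, the $\Lambda$-module $B_P(V)$ is free of rank $\rk V$.
\item For almost perfect $S$-modules $K, L$ and for $M \in \Coh(S)$, the natural maps give
\begin{gather*}
B_P(K) \otimes_\Lambda B_P(L) = B_P(K \otimes_S L), \\
B_P(\iHom_S(K,M)) = \Hom_\Lambda(B_PK, B_PM).
\end{gather*}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $T = \Sym(\bigoplus h^N)$, with countably many summands for each isomorphism class of coherent $N$. Each summand gives a \emph{tautological section} in $\pi_0T(N)$.

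Let $x$ be a fiber functor on $\kappa(P)$ over a field, and write $x(N)$ for $x(N/PN)$. Since $S$ has no nonzero negligible subobjects, the map $\pi_0\Hom(N^{\otimes d},S) \to (x(N)^{\otimes d})^\vee$ is injective. Take coinvariants, and pass to the colimit over finite subsums. We see that the ring $D = \pi_0T(S)$ embeds in the ring of polynomial functions on the product of the spaces $x(N)$, one for each summand. In particular $D$ is a domain. Under this embedding the tautological sections correspond to independent generic vectors.

Lemma \ref{killing} gives a faithfully coflat map $T \to B$ with $B$ t-exact, and $D \subseteq B(S)$. Let $B_P$ be obtained from $B$ by inverting the elements of $B(\Ocal)$ whose image in $B(S)$ lies in $D \smallsetminus \{0\}$. Then $B_P$ is t-exact and $\Lambda \neq 0$. If $I \not\subseteq P$, a tautological section of $I$ gives a nonzero linear function, so it is inverted. It acts by zero on $B(N)$ when $IN = 0$. This proves (1).

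Let $V \in \Coh(S)$ have rank $n$, and choose $V'$ and $e$ as in remark \ref{duality data}. Take distinct tautological sections $s_1,\dots,s_n$ of $V$ and $t_1,\dots,t_n$ of $V'$. The determinant of the matrix $(e(t_i,s_j))$ is a nonzero polynomial, hence a unit in $\Lambda$. Replacing the $t_i$ by linear combinations in $B_P(V')$, we may assume $e(t_i,s_j) = \delta_{ij}$.

Let $E = \pi_0\iHom(V,V)$. Contraction along $e$ defines a map $\wedge^{n+1}V \otimes V'^{\otimes n} \to V$. By adjunction we get $\gamma : V^{\otimes n} \otimes V'^{\otimes n} \to E$, given by the formula
\[
\gamma(v_1,\dots,v_n,w_1,\dots,w_n)(v_0) = \sum_{\sigma \in \Sigma_{n+1}} \operatorname{sgn}(\sigma)\, v_{\sigma(0)} \prod_{i=1}^n e(w_i, v_{\sigma(i)}).
\]
Any ideal killing $\wedge^{n+1}V$ kills the image of $\gamma$, so $B_P(\gamma) = 0$. Evaluating on $(s_1,\dots,t_n)$ gives Cramer's rule:
\[
1 = \sum_i s_i \otimes t_i \quad \text{in } B_P(E).
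\]
For any $S$-module $M$, the ring $B_P(E)$ acts on $B_P(V \otimes_S M)$ and on $B_P(\iHom_S(V,M))$. Hence $(m_i) \mapsto \sum s_i \otimes m_i$ is an isomorphism $B_P(M)^n \to B_P(V \otimes_S M)$, with inverse $z \mapsto (e(t_i,z))$. Likewise, evaluation on the $s_i$ is an isomorphism $B_P(\iHom_S(V,M)) \to B_P(M)^n$.

This proves (2), and it proves (3) for $K = V$. The case of bounded $K$ follows by exactness. The general case follows because each homotopy group involved depends only on a truncation of $K$.
\end{proof}

\begin{corollary}\label{generic flatness}
For $V, M \in \Coh(S)$ and $i > 0$, the object $\pi_i(V \otimes_S M)$ is negligible.
\end{corollary}

\begin{proof}
Its image under $B_P$ is zero, so it has rank zero.
\end{proof}

\subsection{Completion at a prime}\label{ss completion}

For connective $K \in \C$, let $b_i(K,P) = \rk \pi_i(S \otimes K)$.

\begin{proposition}\label{local}
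There are a ring $A_P$ and a t-exact symmetric monoidal functor $\omega_P : \C \to \APerf(A_P)$ such that:
\begin{enumerate}[\normalfont (1)]
\item $\omega_P$ vanishes on negligible objects, and agrees with $B_P$ on $\Coh(S)$.
\item For connective $K$, the module $\omega_P(K)$ has a cell structure with $b_i(K,P)$ cells of dimension $i$.
\item For coherent $N, M$ we have $\omega_P(\iHom(N,M)) = \Hom_{A_P}(\omega_PN, \omega_PM)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: construction.} Let $\C_P \subseteq \C$ consist of the bounded objects whose homotopy is killed by a power of $P$. For $K \in \C$ and $M \in \C_P$, the object $\iHom(K,M)$ is the bounded filtered colimit of its truncations $\tau_{\geq -n}$, and these lie in $\C_P$. By \eqref{day}, the functors vanishing on $\C_P$ form a tensor ideal of $\Pcal(\C)$. Restriction to $\C_P$ followed by right Kan extension is therefore a symmetric monoidal localization. Apply it to $B_P$. We obtain a map of algebras $B_P \to \omega$, which is an isomorphism on $\C_P$, where
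\[
\omega(K) = \lim_{K \to M,\ M \in \C_P} B_P(M).
\]
We have $\omega(K) = \lim_n \omega(\tau_{\leq n}K)$. Put $\omega_P = \omega$ and $A_P = A = \omega(\one)$.

Let $N$ be coherent. By (N3) each tower $\{\pi_i(S \otimes P^nN)\}_n$ is pro-zero. Hence
\[
\colim_n \Hom(P^nN,M) = \colim_n \Hom_S(S \otimes P^nN, M) = 0
\]
for $M \in \Coh(S)$. The first colimit then vanishes for all $M \in \C_P$. It follows that
\begin{equation}\label{completion}
\omega(N) = \lim_n B_P(N/P^nN).
\end{equation}
The transition maps are surjective, so $\omega(N)$ is discrete. Thus $\omega$ is t-exact, and (1) holds. By t-exactness, $\omega$ and $B_P$ agree on all the objects appearing in proposition \ref{generic}(3).

\emph{Step 2: a Koszul computation}, following \cite{Serre} chapter IV. By \eqref{completion}, $\omega(N)$ is complete for the filtration $F^n = \omega(P^nN)$. Its graded pieces are $B_P(\gr^nN)$, where $\gr^nN = P^nN/P^{n+1}N$. Choose $f_1,\dots,f_r \in \omega(P)$ lifting a basis of $B_P(P/P^2)$.

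Let $C_j$ be the subcomplex of the Koszul complex of $f$ on $\omega(N)$ whose term in degree $i$ is $\wedge^i(\QQ^r) \otimes F^{j-i}$. Here $F^n = F^0$ for $n < 0$. Then $C_j/C_{j+1}$ is the image under $B_P$ of the complex with terms $\wedge^i(P/P^2) \otimes \gr^{j-i}N$ in $\kappa(P)$. A fiber functor on $\kappa(P)$ turns $\gr N$ into a finitely generated graded module over a polynomial ring, generated in degree zero. So this complex is acyclic for $j \gg 0$, and has no zeroth homology for $j > 0$.

By completeness, $C_j$ is acyclic for $j \gg 0$, and $F^1 = (f)F^0$. Taking $N = \Ocal$ gives $\pi_0A/(f) = \Lambda$. Each $\omega(K)$ is derived $(f)$-complete, since its homotopy groups are limits as in \eqref{completion}.

The map from the Koszul complex of $F^{n+r}$ to that of $F^n$ factors through $C_{n+r}$. So the tower $\omega(P^nN) \otimes_{\QQ[f]} \QQ$ has pro-zero homotopy groups, concentrated in degrees $[0,r]$. The map $A \to \Lambda$ factors through $A \otimes_{\QQ[f]} \QQ$. We conclude that the tower $\Lambda \otimes_A \omega(P^nN)$ has pro-zero homotopy groups.

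\emph{Step 3: reduction to the residue ring.} Let $Q(K)$ be the cofiber of
\[
\Lambda \otimes_A \omega(K) \to \omega(S \otimes K).
\]
We claim that $Q = 0$. The functor $Q$ is exact and $Q(\one) = 0$. For $V \in \Coh(S)$ we have $S \otimes V = (S \otimes S) \otimes_S V$. So proposition \ref{generic} gives $Q(V) = Q(S)^{\oplus \rk V}$.

Suppose that $Q(K)$ is $m$-connective for all connective $K$, as is the case for $m = 0$. The fiber of $\one \to S$ is connective, so $Q(S)$ is $(m+1)$-connective. The same then holds for $Q(N/P^nN)$ when $N$ is coherent. Hence $\pi_mQ(P^nN) \to \pi_mQ(N)$ is surjective for all $n$. The source is pro-zero by steps 1 and 2, so $\pi_mQ(N) = 0$. For connective $K$ we get $\pi_mQ(K) = \pi_mQ(\pi_0K) = 0$. The claim follows by induction on $m$.

\emph{Step 4: cells and tensor products.} Let $K$ be connective. By step 3,
\[
\Lambda \otimes_A \omega(K) \simeq \bigoplus_i \Sigma^i\Lambda^{b_i(K,P)}.
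\]
Lift a basis in degree zero to a map $A^{b_0} \to \omega(K)$. Its cofiber is derived $(f)$-complete, and has $\pi_0 = 0$ by the derived Nakayama lemma. Repeating this with the cofiber proves (2). In particular $\omega(K)$ is almost perfect.

The map $\omega(K) \otimes_A \omega(L) \to \omega(K \otimes L)$ becomes an isomorphism over $\Lambda$, by step 3 and proposition \ref{generic}(3). Its cofiber is almost perfect and $(f)$ lies in the Jacobson radical of $\pi_0A$. So it is an isomorphism.

\emph{Step 5: internal Homs.} If $M \in \Coh(S)$ then $\iHom(N,M) = \iHom_S(S \otimes N, M)$. In this case (3) follows from step 3 and proposition \ref{generic}(3). For general $M$ we deduce that (3) holds for each $M/P^nM$. In view of \eqref{completion}, it remains to show
\[
\lim_n \omega(\iHom(N,P^nM)) = 0.
\]
Let $E_n = \pi_i\iHom(N,P^nM)$. By (N3), the tower $\{E_n/P^kE_n\}_n$ is pro-zero for each $k$. So, with all limits derived,
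\[
\lim_n \omega(E_n) = \lim_k \lim_n B_P(E_n/P^kE_n) = 0.
\]
The Milnor sequence finishes the proof.
\end{proof}

\subsection{The product over all primes}\label{ss product}

\begin{lemma}\label{betti}
For fixed connective $K \in \C$ and fixed $i$, the numbers $b_i(K,P)$ are bounded independently of $P$.
\end{lemma}

\begin{proof}
Every ideal contains a finite product of primes containing it. By Noetherian induction it therefore suffices to find, for each prime $P$, an ideal $I \supsetneq P$ such that $b_i(K,P') \leq b_i(K,P)$ for all primes $P' \supseteq P$ not containing $I$.

Let $S = \Ocal/P$ and $V_j = \pi_j(S \otimes K)$. For $j \leq i$ choose duality data for $V_j$ as in remark \ref{duality data}. Choose $I$ killing the following finitely many negligible objects: the kernels and cokernels of the maps $W \to S$, the images of the differences between the two sides of the triangle identities, and the objects $\wedge^{\rk V_j+1}V_j$.

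For $P'$ as above, $\omega_{P'}$ kills all these objects. So $\omega_{P'}(V_j)$ is a projective module of rank at most $\rk V_j$ over the discrete ring $\omega_{P'}(S)$, for each $j \leq i$. Now $\omega_{P'}(\Ocal/P' \otimes K)$ is a base change of $\omega_{P'}(S \otimes K)$. By projectivity its $i$-th homotopy group is the base change of $\omega_{P'}(V_i)$. This gives the inequality.
\end{proof}

\begin{proof}[Proof of theorem \ref{existence}]
Let $\omega = \prod_P \omega_P$ and $A = \prod_P A_P$. Then $\omega$ is a t-exact algebra in $\Pcal(\C)$.

Let $K$ be connective. The product of the $m$-skeleta of the modules $\omega_P(K)$ maps to $\omega(K)$ with $(m+1)$-connective cofiber. It is a finite extension of shifts of the modules $\prod_P A_P^{b_i(K,P)}$, which are finitely generated projective by lemma \ref{betti}. So $\omega(K)$ is almost perfect.

We have $A_P \otimes_A \omega(K) = \omega_P(K)$. Tensoring with an almost perfect module commutes with products of connective modules. Hence $\omega$ is symmetric monoidal. For coherent $N$ and $M$, both sides of the map $\omega(\iHom(N,M)) \to \Hom_A(\omega N,\omega M)$ are the products of their analogues for the $\omega_P$. So this map is an isomorphism.

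By remark \ref{basic}, $\omega$ extends to a point of $\Spec(\A)(A)$, which is left exact and closed. A nonzero object of the heart has a coherent subobject with prime annihilator $P$. This subobject has positive rank in $\kappa(P)$, so $\omega_P$ does not kill it. Since $\A$ is complete, $\omega$ is conservative.
\end{proof}

\section{Uniqueness of fiber functors}

In this section $\A$ is residually Tannakian, and $\omega \in \Spec(\A)(A)$ is any flat fiber functor. We compare $\omega$ with an arbitrary point $F \in \Spec(\A)(R)$. We show in \ref{ss coherence} that $F$ preserves almost perfect objects, and in \ref{ss unique} that $F$ is locally a base change of $\omega$.

\subsection{Automatic coherence}\label{ss coherence}

\begin{proposition}\label{coherence}
Every $F \in \Spec(\A)(R)$ sends $\C$ to $\APerf(R)$.
\end{proposition}

\begin{lemma}\label{nil}
Let $J_1,\dots,J_k$ be ideals of $\pi_0R$ whose product is zero. A bounded below $R$-module is almost perfect if its base change to each $\pi_0R/J_i$ is almost perfect.
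\end{lemma}

\begin{proof}
The lowest homotopy group is finitely generated modulo each $J_i$, hence finitely generated. Pass to the cofiber of a map from a shifted finite free module which hits generators, and repeat.
\end{proof}

\begin{proof}[Proof of proposition \ref{coherence}]
For an ideal $I$, let $J(I)$ be the image of $\pi_0F(I) \to \pi_0R$. This operation preserves products of ideals. Let $H(I)$ be the assertion of the proposition for all $F$ with $R$ discrete and $J(I) = 0$. By lemma \ref{nil} it suffices to prove $H(0)$, and $H(I)$ holds if it holds for all primes containing $I$. By Noetherian induction we must prove $H(P)$ for a prime $P$, assuming $H(I)$ for all $I \supsetneq P$.

Let $S = \Ocal/P$. Since $\pi_0F(S) = R$, we have a symmetric monoidal functor $F_S = R \otimes_{F(S)} F(-)$ on $S$-modules, and $F(K) = F_S(S \otimes K)$. By the Bar resolution, $F$ preserves almost perfect objects if and only if $F_S$ does. By Postnikov towers it is enough to treat $F_S(V)$ for $V \in \Coh(S)$.

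\emph{Step 1.} Let $I \supsetneq P$ and $J = J(I)$. We show that $J^n \subseteq J_0$ for some $n$ and some finitely generated ideal $J_0 \subseteq J$.

Call an $S$-module \emph{small} if it is bounded, with coherent homotopy killed by a power of $I$. Let $\Gamma$ be the filtered colimit of the small modules $E$ equipped with a map to $S$. Those with $E = \tau_{\leq 0}E$ are cofinal, so this is a bounded filtered colimit. Let $L$ be the cofiber of $\Gamma \to S$. Then $L$ is bounded above, and $\Hom_S(E,L) = 0$ for small $E$. Testing against coherent objects gives $\iHom(\Ocal/I, L) = 0$.

The ideal $\mathfrak a = \omega(I)$ of $\pi_0A$ is finitely generated. By closedness, $\Hom_A(\pi_0A/\mathfrak a, \omega L) = 0$. The Koszul complex on generators of $\mathfrak a$ is self dual up to a shift, and its homotopy groups are killed by a power of $\mathfrak a$. Since $\omega L$ is bounded above, its tensor product with this complex vanishes. The module $\omega(L \otimes_S \Ocal/I)$ is a retract of its own tensor product with the Koszul complex, so it vanishes too. Thus $L \otimes_S \Ocal/I = 0$, and so $F_S(L) \otimes_R R/J = 0$.

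The map $R \to F_S(L)$ therefore becomes null over $R/J_0$ for some finitely generated $J_0 \subseteq J$. Then $R/J_0$ is a retract of $F_S(\Gamma) \otimes_R R/J_0$, hence of $F_S(E) \otimes_R R/J_0$ for some small $E$. The homotopy groups of the latter are killed by a power of $J$. This proves the claim.

\emph{Step 2.} Suppose that $V$ is killed by some $I \supsetneq P$. Let $R_1 = R \otimes_{\QQ[f]} \QQ$ be the Koszul algebra on generators $f$ of $J_0$. By $H(I)$, step 1 and lemma \ref{nil}, the module $F_S(V) \otimes_R R_1$ is almost perfect over $R_1$, hence over $R$. The elements $f$ vanish in the ring $F_S(\Ocal/I)$, which acts on $F_S(V)$. So $F_S(V)$ is a retract of $F_S(V) \otimes_R R_1$. We conclude that $F_S$ sends negligible almost perfect $S$-modules to $\APerf(R)$.

\emph{Step 3.} Let $V$ be arbitrary, and choose $V', W, e, c$ as in remark \ref{duality data}. Let $\widetilde W$ be the pullback of $c$ along $V \otimes_S V' \to \pi_0(V \otimes V')$. Consider the composite
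\[
u : \widetilde W \otimes_S V \to V \otimes_S V' \otimes_S V \to V.
\]
By corollary \ref{generic flatness} and the triangle identity, the cofibers of $\widetilde W \to S$ and of $u$ are negligible. By step 2, both $F_S(\widetilde W)$ and the cofiber of $F_S(u)$ are almost perfect.

Write $F_S(V)$ as a filtered colimit of connective perfect modules $K_\alpha$. For each $m$, the map $F_S(\widetilde W) \to \tau_{\leq m}(F_SV \otimes_R F_SV')$ lifts to some $\tau_{\leq m}(K_\alpha \otimes_R F_SV')$. So $\tau_{\leq m}F_S(u)$ factors through $\tau_{\leq m}K_\alpha$.

Given a filtered system of discrete $R$-modules $M_\beta$, let $D(K)$ be the cofiber of
\[
\colim \Hom_R(K,M_\beta) \to \Hom_R(K, \colim M_\beta).
\]
The functor $D$ vanishes on almost perfect modules. For connective $K$, each homotopy group of $D(K)$ depends only on a truncation of $K$. Hence $D(F_S(u))$ is an isomorphism which is zero on homotopy groups, and $D(F_SV) = 0$. By d\'evissage, $\Hom_R(F_SV,-)$ preserves all bounded filtered colimits, as required.
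\end{proof}

\subsection{Comparison with a flat fiber functor}\label{ss unique}

By proposition \ref{coherence}, $F$ induces a symmetric monoidal functor $F_! : \Pcal(\C) \to \Pcal(R)$ with $F_!h^K = h^{FK}$. Its right adjoint is precomposition with $F$. If $G : \Mod_R \to \Sp(\A)$ is the right adjoint of $F$, then $(F_!\Phi)(M) = \Phi(GM)$.

\begin{notation}
Let $T_F = F_!(\omega)$. By lemma \ref{omega coflat} it is a faithfully coflat algebra in $\Pcal(R)$, and $T_F(M) = \omega(GM)$ for bounded above $M$. For any algebra $T$ in $\Pcal(R)$, let $\Spec_R(T)$ be the stack over $R$ given by
\[
R' \mapsto \Map_{\CAlg(\Pcal(R))}(T, \iota R').
\]
\end{notation}

The construction $\Spec_R$ sends pushouts to pullbacks, commutes with base change in $R$, and sends $\iota R'$ to $\Spec(R')$.

\begin{lemma}\label{surjective}
If $T \to T'$ is faithfully coflat then $\Spec_R(T') \to \Spec_R(T)$ is surjective. Its base change to any affine scheme $\Spec(R')$ is the spectrum of a faithfully coflat algebra in $\Pcal(R')$.
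\end{lemma}

\begin{proof}
The second claim holds because faithfully coflat maps are stable under base change. The first then follows from lemmas \ref{killing} and \ref{flat}.
\end{proof}

\begin{theorem}\label{uniqueness}
There is an equivalence
\[
\Spec(A) \times_{\Spec(\A)} \Spec(R) = \Spec_R(T_F).
\]
In particular, $\omega : \Spec(A) \to \Spec(\A)$ is surjective.
\end{theorem}

We need one fact from commutative algebra.

\begin{lemma}\label{mccoy}
Let $\Lambda$ be a discrete ring and $Q \in \APerf(\Lambda)$. If $\Hom_\Lambda(Q,\Lambda) = 0$ then $Q = 0$.
\end{lemma}

\begin{proof}
Otherwise we may assume that $Q$ is connective with $\pi_0Q \neq 0$. The zeroth Fitting ideal $J$ of $\pi_0Q$ is finitely generated and proper. The Koszul complex on its generators is nonzero and perfect, so it has a nonzero dual. It is a finite extension of shifted $\Lambda/J$-modules, so $Y = \Hom_\Lambda(\Lambda/J,\Lambda)$ is nonzero.

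Let $H$ be the top nonzero homotopy group of $Y$. We have $\Hom_\Lambda(Q,Y) = 0$, so there are no nonzero maps $\pi_0Q \to H$. A presentation matrix of $\pi_0Q$ thus gives an injection $H^r \to H^s$. By McCoy's theorem (\cite{Northcott} chapter 3), no nonzero element of $H$ is then killed by all the $r \times r$ minors. But these minors generate $J$, which kills $H$.
\end{proof}

\begin{proof}[Proof of theorem \ref{uniqueness}]
By adjunction, a map $T_F \to \iota R'$ is a map $\omega \to R' \otimes_R F$ of algebras in $\Pcal(\C)$. This is the same as a ring map $A \to R'$ together with a symmetric monoidal transformation
\[
\eta : R' \otimes_A \omega \to R' \otimes_R F
\]
of functors $\C \to \Mod_{R'}$. By remark \ref{basic}, we must show that $\eta$ is always invertible.

Invertibility is stable under base change and is fpqc local. By lemmas \ref{killing}, \ref{flat} and \ref{surjective}, we may therefore assume that $T_F \to \iota R'$ is faithfully coflat and that $R'$ is flat over $R$.

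Fix $K \in \C$. For a $T_F$-module $\Phi$ and a bounded above $R$-module $M$, the map $\omega(K) \to T_F(FK)$ and the action on $\Phi$ give a natural map
\[
\theta_\Phi : \Phi(\Hom_R(FK,M)) \to \Hom_A(\omega K, \Phi(M)).
\]
We have $G\Hom_R(FK,M) = \iHom(K,GM)$. So for $\Phi = T_F$ the map $\theta_\Phi$ is an isomorphism, because $\omega$ is closed. By \eqref{day}, the same holds for $\Phi = T_F \otimes h^L$: replace $M$ by $\Hom_R(L,M)$. Both sides are exact in $\Phi$. They commute with filtered colimits of coflat modules, since $\omega K$ is almost perfect and the modules $\Phi(M)$ are uniformly bounded above. So $\theta_\Phi$ is an isomorphism for every coflat $T_F$-module.

Take $\Phi = \iota R'$ and $M = \pi_0R$. Since $FK$ is almost perfect and $R'$ is flat, $\theta_\Phi$ is the map
\[
\eta_K^* : \Hom_{R'}(R' \otimes_R FK, \pi_0R') \to \Hom_{R'}(R' \otimes_A \omega K, \pi_0R').
\]
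The cofiber $Q$ of $\eta_K$ is almost perfect. Lemma \ref{mccoy} gives $Q \otimes_{R'} \pi_0R' = 0$, and hence $Q = 0$.
\end{proof}

\section{Recognition and its consequences}

We now prove the results of the introduction. Theorem \ref{main recognition} is proved in \ref{ss recognition}, theorem \ref{main duality} in \ref{ss duality}, and corollary \ref{main gaga} in \ref{ss gaga}.

\subsection{The stack of fiber functors}\label{ss recognition}

Call a map of stacks a \emph{coaffine cover} if its base change to each affine scheme $\Spec(R)$ has the form $\Spec_R(T)$ with $T$ faithfully coflat.

\begin{lemma}\label{covering}
Finite composites of coaffine covers form a covering class.
\end{lemma}

\begin{proof}
They are surjective by lemma \ref{surjective}, and closed under composition and base change. Let $Z \to Z_1 \to Y$ be such a composite, with $Y$ affine and $Z \to Z_1$ a coaffine cover. By induction on the length, there is $V_1 \to Z_1$ in the class with $V_1 = \Spec(R)$ faithfully flat over $Y$. Write $Z \times_{Z_1} V_1 = \Spec_R(T)$. Lemmas \ref{killing}, \ref{flat} and \ref{surjective} give a coaffine cover $V \to \Spec_R(T)$ with $V$ affine and faithfully flat over $V_1$. The map $V \to Z$ is as required.
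\end{proof}

\begin{lemma}\label{cohomology}
Let $T \in \Pcal(R)$ be a faithfully coflat algebra and let $M \in \Mod_R$ be bounded above. Then the natural map
\[
T(M) \to \Gamma(\Spec_R(T), M) = \lim_{T \to \iota R'} R' \otimes_R M
\]
is an isomorphism.
\end{lemma}

\begin{proof}
We may assume that $M$ lies in degrees $\leq 0$. Let $Q(T)$ be the fiber. By lemmas \ref{covering} and \ref{stacks}, $\Spec_R(T)$ has a hypercover by affines flat over $R$. So $Q(T)$ lies in degrees $\leq 0$.

Choose a faithfully coflat map $T \to T^0 = \iota R'$, and let $T^\bullet$ be its \v{C}ech conerve. Each $T^n$ is faithfully coflat. The fiber of $T \to \Tot_n T^\bullet$ is $\Sigma^{-n-1}(T^0/T)^{\otimes_T (n+1)}$, whose value on $M$ lies in degrees $\leq -n-1$. Hence $T(M) = \Tot T^\bullet(M)$. By lemma \ref{surjective} the same descent holds for $\Gamma$, so $Q(T) = \Tot Q(T^\bullet)$.

Now $Q(T^0) = 0$. Thus if $Q$ lies in degrees $\leq -k$ for all faithfully coflat algebras, it lies in degrees $\leq -k-1$ for all of them. So $Q = 0$.
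\end{proof}

\begin{proposition}\label{reconstruction}
Let $\A$ be residually Tannakian, with a flat fiber functor $\omega$ over $A$. Then $p : U = \Spec(A) \to \Spec(\A)$ is an atlas, and $\A \to \QCoh(\Spec(\A))^\cn$ is an equivalence.
\end{proposition}

\begin{proof}
Write $X = \Spec(\A)$. By theorem \ref{uniqueness}, $p$ is a coaffine cover. It is an atlas by lemma \ref{covering}.

The composite of $\A \to \QCoh(X)^\cn$ with $p^*$ is $\omega$. On $n$-truncated objects, $\omega$ and $p^*$ are conservative left adjoints which preserve finite limits, and hence totalizations. So both are comonadic. Let $\omega_*$ be the right adjoint of $\omega$ on stable categories. The induced map of comonads is the connective cover of the canonical map $\omega\omega_*M \to p^*p_*M$.

The source of this map is $T_\omega(M)$. By lemma \ref{stacks}(4) and theorem \ref{uniqueness}, its target is
\[
\Gamma(U \times_X U, \mathrm{pr}_2^*M) = \Gamma(\Spec_A(T_\omega), M).
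\]
At a point $(a,b,\eta : a^*\omega \simeq b^*\omega)$ of $U \times_X U$, the map is $\eta$ followed by the counit of the adjunction. So it is the map of lemma \ref{cohomology}, and it is an isomorphism for truncated $M$.

By the dual of \cite{HA} corollary 4.7.3.16, the functor $\A \to \QCoh(X)^\cn$ is an equivalence on $n$-truncated objects for all $n$. Both categories are complete, so it is an equivalence.
\end{proof}

\begin{proof}[Proof of theorem \ref{main recognition}]
Theorem \ref{existence} and proposition \ref{reconstruction} give $(1) \Rightarrow (3)$. Clearly $(3) \Rightarrow (2)$. Proposition \ref{necessity} gives $(2) \Rightarrow (1)$.
\end{proof}

\subsection{Tannaka duality}\label{ss duality}

\begin{notation}\label{affinization}
Let $p : U = \Spec(A) \to X$ be an atlas with $A$ Noetherian, and put $\omega = p^*$. By lemma \ref{stacks}(4), the algebra $T_\omega \in \Pcal(A)$ computes the cohomology of $U \times_X U$:
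\[
T_\omega(M) = \Gamma(U \times_X U, \mathrm{pr}_2^*M)
\]
for all bounded above $M$. We call $\Spec_A(T_\omega)$ the \emph{affinization} of $U \times_X U$ over $U$.
\end{notation}

\begin{proof}[Proof of theorem \ref{main duality}]
By proposition \ref{necessity}, $\QCoh(X)^\cn$ is residually Tannakian and $p^*$ is a flat fiber functor. Theorem \ref{uniqueness} gives (1) and the first claim of (3). Proposition \ref{reconstruction} gives (2). Finally, $U$ surjects onto both $X$ and $\widetilde X$. So $X \to \widetilde X$ is an isomorphism if and only if $U \times_X U \to U \times_{\widetilde X} U$ is one.
\end{proof}

\begin{example}
Suppose that $p$ is representable by quasi-compact quasi-separated algebraic spaces, as it is for algebraic $1$-stacks. Then $p_*$ preserves colimits, and satisfies base change and the projection formula (\cite{SAG} section 3.4.2). It is conservative because $U$ is affine. Hence $\Mod_A = \Mod_{p_*\Ocal_U}(\QCoh(X))$, and so
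\[
\Mod_A \otimes_{\QCoh(X)} \Mod_A = \Mod_C,
\]
where $C = \Gamma(U \times_X U, \Ocal)$ is a possibly nonconnective ring. The affinization is thus the familiar functor $R \mapsto \Map(C,R)$.

For instance, let $X = BE$ for an abelian variety $E$ over a field of characteristic zero. All fiber functors linear over that field are locally isomorphic to the standard one. Its stack of automorphisms is the classifying stack of the vector group $H^1(E,\Ocal)^\vee$.
\end{example}

\begin{corollary}\label{qcqs}
Part (1) of theorem \ref{main duality} holds for every quasi-compact quasi-separated classical algebraic stack $X$ over $\QQ$.
\end{corollary}

\begin{proof}
By Rydh's approximation theorem \cite{Rydh}, there is an affine map $X \to X_0$ with $X_0$ an algebraic stack of finite presentation over $\QQ$. Write $X = \Spec_{X_0}(B)$. A fiber functor on $\QCoh(X)^\cn$ is a fiber functor $F_0$ on $\QCoh(X_0)^\cn$ together with an $R$-algebra map $F_0(B) \to R$. After a faithfully flat extension we have $F_0 = x^*$, where $x$ factors through an atlas of $X_0$. The algebra map is then a lift of $x$ to $X$.
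\end{proof}

\subsection{Algebraization}\label{ss gaga}

\begin{proof}[Proof of corollary \ref{main gaga}]
In both cases $Z$ is quasi-compact, $\Ocal_Z$ is coherent with Noetherian stalks, and coherent sheaves satisfy the ascending chain condition. For complex spaces see \cite{GR} chapters 2 and 5.

Let $\C_Z$ be the category of homologically bounded below complexes of $\Ocal_Z$-modules with coherent homology. Let $\A$ be the completion of $\Ind(\C_Z^\cn)$. It is a tensor category with $\A_{\leq n} = \Ind((\C_Z^\cn)_{\leq n})$. So (N1) and (N2) hold. The coherent objects of $\A$ are the coherent sheaves on $Z$, and the bounded almost perfect objects form $\mathrm D^b_{\mathrm{coh}}(Z)$.

Testing against objects of $\C_Z$ shows that the functors in (N3) are the usual Tor and Ext sheaves. The containment required by (N3) holds at each stalk for some $n$, by the argument of proposition \ref{necessity}(1). By coherence it holds in a neighborhood, and by quasi-compactness one $n$ works everywhere.

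In the same way, a coherent sheaf whose stalks are killed by powers of an ideal $I$ is killed by a single power of $I$. The argument with Fitting ideals in proposition \ref{necessity}(2), applied to stalks, then shows that $\A$ is residually Tannakian. By theorem \ref{main recognition} we may take $Z^{\mathrm{alg}} = \Spec(\A)$.
\end{proof}

\begin{thebibliography}{NTV26}

\bibitem[BHL17]{BHL} B. Bhatt and D. Halpern-Leistner, \emph{Tannaka duality revisited}, Adv. Math. 316 (2017).

\bibitem[BCN21]{BCN} L. Brantner, R. Campos and J. Nuiten, \emph{PD operads and explicit partition Lie algebras}, preprint, 2021.

\bibitem[Del90]{Deligne} P. Deligne, \emph{Cat\'egories tannakiennes}, The Grothendieck Festschrift II, Birkh\"auser, 1990.

\bibitem[GR84]{GR} H. Grauert and R. Remmert, \emph{Coherent analytic sheaves}, Springer, 1984.

\bibitem[HR19]{HR} J. Hall and D. Rydh, \emph{Coherent Tannaka duality and algebraicity of Hom-stacks}, Algebra Number Theory 13 (2019).

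\bibitem[Iwa14]{Iwanari} I. Iwanari, \emph{Tannaka duality and stable infinity-categories}, arXiv:1409.3321.

\bibitem[Lur04]{LurieTannaka} J. Lurie, \emph{Tannaka duality for geometric stacks}, arXiv:math/0412266.

\bibitem[Lur11]{DAGVIII} J. Lurie, \emph{Derived algebraic geometry VIII: quasi-coherent sheaves and Tannaka duality theorems}, 2011.

\bibitem[Lur17]{HA} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem[Lur18]{SAG} J. Lurie, \emph{Spectral algebraic geometry}, 2018.

\bibitem[MS26]{MS} J. Mundinger and S. Sahai, \emph{Tannakian reconstruction in derived algebraic geometry}, arXiv:2608.00999.

\bibitem[Nor76]{Northcott} D. G. Northcott, \emph{Finite free resolutions}, Cambridge University Press, 1976.

\bibitem[NTV26]{NTV} J. Nuiten, B. To\"en and G. Vezzosi, \emph{Algebraic $\infty$-categories, $\Theta$-categories and Tannakian duality}, arXiv:2612.24919.

\bibitem[Ryd23]{Rydh} D. Rydh, \emph{Absolute noetherian approximation of algebraic stacks}, arXiv:2311.09208.

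\bibitem[Sch12]{Schappi1} D. Sch\"appi, \emph{A characterization of categories of coherent sheaves of certain algebraic stacks}, arXiv:1206.2764.

\bibitem[Sch15]{Schappi2} D. Sch\"appi, \emph{Constructing colimits by gluing vector bundles}, arXiv:1505.04596.

\bibitem[Ser00]{Serre} J.-P. Serre, \emph{Local algebra}, Springer, 2000.

\bibitem[Ste23]{Stefanich} G. Stefanich, \emph{Tannaka duality and $1$-affineness}, arXiv:2311.04515.

\bibitem[To\"e06]{Toen} B. To\"en, \emph{Champs affines}, Selecta Math. 12 (2006).

\bibitem[Wal12]{Wallbridge} J. Wallbridge, \emph{Tannaka duality over ring spectra}, arXiv:1204.5787.

\end{thebibliography}

\end{document}
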